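\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tW}{\widetilde{W}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
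\DeclareMathOperator{\val}{val}

\begin{document}
\title{Smooth Limits of Surfaces in $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study smooth surfaces of Picard number one that are limits of surfaces of degree $d$ in $\PP^3$. We prove that such a limit is again a surface in $\PP^3$ if $d$ is a prime no greater than $71$, or if $d$ is any prime and the general limit of plane sections is unibranch. We also prove, for every $d\geq4$, that a smooth limit with simple primitive Hodge structure is a surface in $\PP^3$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the two-dimensional form of a question of Mori. Hypersurfaces of composite degree can specialise to smooth varieties that are not hypersurfaces, and Mori asked whether this is impossible in prime degree and dimension at least three~\cite[p.~642]{Mori}. Ottem and Schreieder~\cite{OS} have shown that it is impossible for quintics and for septic threefolds. In lower dimensions there are counterexamples: Griffin~\cite{Gri} and DeVleming and Stapleton~\cite{DS} found curves, and Horikawa~\cite{Hor} found limits of quintic surfaces. In dimension at least three a smooth limit has Picard number one, whereas Horikawa's limits do not. The natural question for surfaces is therefore whether a smooth limit \emph{of Picard number one}, in prime degree, is a hypersurface. For quintics this is answered by Horikawa's classification.

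We show that the answer is yes for all primes $d\leq71$ (Theorem~\ref{thm:71}). It is also yes for every prime if the general limit of plane sections is unibranch (Theorem~\ref{thm:unibranch}). In every degree $d\geq4$, prime or not, we show that a smooth limit with simple primitive Hodge structure is a hypersurface (Theorem~\ref{thm:hodge}). We do not settle the Picard number one question for primes $d\geq73$ without one of these extra hypotheses.

The proofs take place on a degeneration of $\PP^3$ that contains the limit surface. Such degenerations were proposed as a source of examples in~\cite{DS}; see also~\cite{DeV,DLT}. Those with canonical singularities are classified~\cite{ADL,HP}, but we have no control on the type of our singularities. Instead we use a translation of affine space, whose limit is a derivation of negative degree, and compare its orbits with limits of planes. The comparison adapts to non-normal surfaces the analysis of degenerations of $\PP^2$ by B\u{a}descu~\cite{Bad} and Manetti~\cite{Man}. Foliations on klt degenerations of projective space were studied by H\"oring and Peternell~\cite{HP}.

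\section{Smooth Limits}
We work over $\C$, and fix an integer $d\geq2$.

\begin{definition}
A \emph{smooth limit of degree $d$} is the special fibre $Y$ of a smooth projective scheme $\cY$ over $\C[[t]]$ whose geometric generic fibre is a surface of degree $d$ in $\PP^3$.
\end{definition}

We replace $t$ by a root whenever convenient, and so assume that the generic fibre is a surface $\{F=0\}\subset\PP^3$. The bundle $\cO(1)$ extends uniquely to a line bundle $\cL$ on $\cY$. Its restriction $L$ to $Y$ satisfies $L^2=d$ and $K_Y=(d-4)L$. The image of $H^0(\cY,\cL)$ is a four-dimensional subspace $V\subset H^0(Y,L)$, and we call its divisors the \emph{limits of plane sections}.

By smooth proper base change and the Lefschetz theorem, $\Pic Y$ is a lattice in which $L$ is primitive. \emph{Throughout we assume that $Y$ has Picard number one.} Thus $\Pic Y=\Z L$ and $L$ is ample.

\begin{example}[Mori]\label{exa:mori}
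Let $d=j\delta$, and let $f$ and $g$ be general forms of degrees $\delta$ and $d$. The equations $f=ty$ and $y^j=g$ define a family in $\PP(1,1,1,1,\delta)$ whose special fibre $Y$ is a $j$-fold cover of $Z=\{f=0\}\subset\PP^3$. The first equation alone degenerates $\PP^3$ to a cone over $Z$. This cone contains $Y$, and its rulings are the orbits of the derivation $\partial/\partial y$, which has degree $-\delta$.
\end{example}

We shall find analogues of $\delta$, $j$, and $Z$ for an arbitrary limit.

\section{Degenerations of Projective Space}
The following result is proved in Appendix~\ref{app}.

\begin{prop}\label{prop:X}
The embedding of the generic fibre of $\cY$ in $\PP^3$ extends to an embedding of $\cY$, as an ample Cartier divisor, in a flat projective scheme $\cX$ over $\C[[t]]$. The special fibre $X$ is a normal variety, and $\cX$ can be chosen so that:
\begin{enumerate}
\item the system $|Y|$ on $X$ has no base points, and $h^0(X,kY)=\binom{kd+3}{3}$ for $k\geq0$;
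\item if $R=\bigoplus_kH^0(X,kY)$ and $z\in R_1$ is the equation of $Y$, then $R\to R/(z)$ has no section as a map of graded rings.
\end{enumerate}
\end{prop}

Since $Y$ is smooth and ample, $X$ has finitely many singular points, none of them on $Y$. Let $\cX^\circ$ be the locus where $\cX$ is smooth over the base, and let $X^\circ$ be its special fibre. Restriction to the generic fibre identifies $\Pic\cX^\circ$ with $\Pic\PP^3$. Hence $\cL$ extends to $\cX^\circ$, and $L$ extends to a Weil divisor class on $X$ with $Y\sim dL$ and $K_X\sim-4L$. Set:
\[
S:=\bigoplus_{k\geq0}H^0(X^\circ,kL).
\]

\begin{lemma}\label{lem:ufd}
We have $\Cl X=\Z L$, and $S$ is a unique factorisation domain. The reduction of $H^0(\cX^\circ,\cL)$ modulo $t$ is a subspace of $S_1$ that restricts isomorphically to $V$.
\end{lemma}
\begin{proof}
Let $M$ be a reflexive sheaf of rank one on $X$ that is trivial on $Y$. Since $M$ has depth at least two at every closed point, $H^1(X,M(-kY))=0$ for large $k$. Kodaira vanishing on $Y$ and descending induction give the same for $k=1$. The trivialising section therefore extends to $X$. Its divisor misses the ample divisor $Y$, and so is zero. Thus $\Cl X\to\Pic Y$ is injective, and $\Cl X=\Z L$. It follows that $S$ is the Cox ring of $X$, which is factorial because $\Cl X$ is free of finite rank~\cite{EKW}.

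The module $H^0(\cX^\circ,\cL)$ is a submodule of rank four of $H^0(\cY,\cL)$. Its reduction injects into $S_1$, and $S_1$ injects into $H^0(Y,L)$ because $d\geq2$. The image is a four-dimensional subspace of $V$.
\end{proof}

We now regard $V$ as a subspace of $S_1$. The \emph{base locus} will always mean that of $V$ on $X$.

\begin{lemma}\label{lem:linear}
The base locus has dimension at most one, and the map $X\dashrightarrow\PP^3$ given by $V$ contracts no divisor to a point. Any three linearly independent elements of $V$ are algebraically independent.
\end{lemma}
\begin{proof}
Since $\Cl X=\Z L$, every member of $|V|$ is a prime divisor. A prime divisor thus lies in at most one member, so its image spans at least a plane. If three independent elements of $V$ mapped $X$ onto a curve, this curve would have degree at least two, and the pullback of a general line would be reducible.
\end{proof}

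\section{Derivations of Negative Degree}
\emph{From here until the appendix we suppose that $Y$ is not isomorphic to a surface of degree $d$ in $\PP^3$.}

\begin{lemma}\label{lem:derivation}
There is a homogeneous derivation $\partial$ of $S$, of degree $-\delta<0$, such that $\partial V=0$ and the induced section of $T_{X^\circ}\otimes L^{-\delta}$ vanishes along no divisor.
\end{lemma}
\begin{proof}
The $\mathbb{G}_m$-torsor of $\cL$ over $\cX^\circ$ has generic fibre $\A^4\setminus0$. Its special fibre is smooth and irreducible, with ring of functions $S$. Take a non-zero constant vector field on $\A^4$. After multiplication by a suitable power of $t$, it is regular on the torsor and non-zero on the special fibre. This gives a non-zero derivation of $S$ of degree $-1$. Divide it by the greatest common divisor of its values, and call the result $\partial$.

Suppose that $\partial V\neq0$. Then $V$ has a basis with $\partial x_0=1$ and $\partial x_i=0$ for $i=1,2,3$. By Lemma~\ref{lem:linear} these four elements are algebraically independent. By Proposition~\ref{prop:X}(1) their monomials span $S_{kd}$ for every $k$. Hence $X\cong\PP^3$ and $Y$ is a surface of degree $d$, contrary to assumption.

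Finally, suppose that the induced section vanishes along a prime divisor $\{g=0\}$. Then $\partial$ is a multiple of the Euler derivation along that divisor. Evaluating on an element of $V$ not divisible by $g$ shows that the multiple is zero. Thus $g$ divides every value of $\partial$, which is impossible.
\end{proof}

Having negative degree, $\partial$ is locally nilpotent. Let $B:=\ker\partial$. We use two standard facts~\cite[Chapter~1]{Fre}: every factor in $S$ of a non-zero element of $B$ lies in $B$; and if $b=\partial f$ is a non-zero element of $B$ then $S[b^{-1}]$ is the polynomial ring $B[b^{-1}][f]$.

Let $Z$ be a smooth projective surface whose function field consists of the fractions of degree zero in $B$, and let $\pi\colon X\dashrightarrow Z$ be the induced map. Over some dense open set $U\subset Z$, the variety $X$ contains an open set $U\times\A^1$ that misses the base locus. We choose $Z$ so that $V$ defines a morphism $Z\to\PP^3$, and write $H$ for the pullback of a plane. By Lemma~\ref{lem:linear}, $H$ is big. We are free to blow up $Z$ further.

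Contracting $\partial$ with a generator of $K_{X^\circ}\otimes L^4$ gives a section
\[
\theta\in H^0(X^\circ,\Omega^2\otimes L^{4-\delta})
\]
that vanishes along no divisor. The pullback of any $2$-form on $Z$ is a multiple of $\theta$.

\begin{prop}\label{prop:delta}
We have $\delta\geq4$.
\end{prop}
\begin{proof}
The map $\pi$ is defined in codimension one, so for $A\in\Pic Z$ we may define $\deg A\in\Z$ by $\pi^*A=(\deg A)L$. Effective classes have non-negative degree. If $h^0(A)\geq2$, or if $A$ is the general fibre of a fibration, then $\deg A\geq1$. We have $\deg H=1$ because the base locus contains no divisor, and $\deg K_Z\leq\delta-4$ by the properties of $\theta$. All this remains true when we contract $(-1)$-curves on which $H$ is trivial, so in this proof we assume that there are none. Suppose that $\delta\leq3$. Then $\deg(K_Z+H)\leq0$.

Suppose first that $K_Z+H$ is not nef. By the cone theorem~\cite{KM}, either $Z=\PP^2$ and $H$ is a line or a conic, or $Z$ is a $\PP^1$-bundle whose fibre $A$ satisfies $H\cdot A=1$. A line is excluded by $h^0(H)\geq4$, and a conic by $\deg H=1$. In the remaining case $h^0(H-A)\geq2$, so $\deg H=\deg A+\deg(H-A)\geq2$, which is false.

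Thus $K_Z+H$ is nef. By the basepoint-free theorem~\cite{KM} some positive multiple has no base points. This multiple has non-positive degree, and so is trivial. Therefore $Z$ is a weak del Pezzo surface with $H=-K_Z$ and $K_Z^2=h^0(H)-1\geq3$. Blow up general points to obtain a weak del Pezzo surface $Z'$ with $K_{Z'}^2=3$. Then $\deg(-K_{Z'})\leq1$. Now $Z'$ is a blow-up of $\PP^2$ in six points, possibly infinitely near, and in the usual basis:
\[
-2K_{Z'}=(2l-e_1-e_2-e_3-e_4)+(2l-e_1-e_2-e_5-e_6)+(2l-e_3-e_4-e_5-e_6).
\]
Each summand has at least two sections. Hence $\deg(-2K_{Z'})\geq3$, a contradiction.
\end{proof}

For non-zero $x\in V$, the derivation $x^\delta\partial$ has degree zero and generates an action of $\Ga$ on $X$. By an \emph{orbit} we mean a one-dimensional orbit of such an action. It is a copy of $\A^1$ in $X^\circ$, and its \emph{endpoint} is the image of $\infty$ under the resulting map $\PP^1\to X$.

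\begin{lemma}\label{lem:endpoint}
The endpoint of an orbit is a singular point of $X$. In particular it does not lie on $Y$.
\end{lemma}
\begin{proof}
Otherwise $L$ pulls back to a line bundle on $\PP^1$, of positive degree. An element $f\in S_d$ that does not vanish at the endpoint then has at least $d$ zeros on the orbit. But $f/x^d$ restricts to a polynomial of degree at most $d/\delta<d$.
\end{proof}

Regard $z$ as an element of $S_d$. Let $j$ be the largest integer such that $\partial^jz\neq0$, and set:
\[
h:=\partial^jz\in B_{d-j\delta}.
\]

\begin{lemma}\label{lem:j}
We have $\partial^jS_d=\C h$ and $j\geq2$. If $d$ is prime then $h$ is not constant.
\end{lemma}
\begin{proof}
Since $X$ has finitely many singular points, general orbits have a common endpoint $P$. Given $f\in S_d$, let $c$ be the value of $f/z$ at $P$. Then $f-cz$ has degree less than $j$ on a general orbit, so $\partial^jf=ch$.

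By Lemma~\ref{lem:endpoint} and the ampleness of $Y$, every orbit meets $Y$. This shows that $j\geq1$. Suppose that $j=1$. If $h$ is not constant then $z/x^d$ is a non-zero constant on a general orbit in $\{h=0\}$, and this orbit misses $Y$. If $h$ is constant then $S=B[z]$, which contradicts Proposition~\ref{prop:X}(2). Hence $j\geq2$. Finally, if $h$ is constant then $d=j\delta$ is composite, by Proposition~\ref{prop:delta}.
\end{proof}

\section{Limits With Simple Hodge Structure}
Recall that the primitive cohomology of a very general surface of degree $d\geq4$ in $\PP^3$ is a simple rational Hodge structure.

\begin{thm}\label{thm:hodge}
Let $Y$ be a smooth limit of degree $d$ and Picard number one that is not a surface of degree $d$ in $\PP^3$. Then there is a dominant rational map from $Y$ to a smooth projective surface $Z$ with $0<p_g(Z)<p_g(Y)$.

Consequently, every smooth limit of degree $d\geq4$ for which $H^2(Y,\Q)_{\mathrm{prim}}$ is simple is a surface of degree $d$ in $\PP^3$.
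\end{thm}
\begin{proof}
Fix a non-zero $x\in V$. Since $z$ is prime, $z/x^d$ is an irreducible polynomial of degree $j$ over $\C(Z)$. Thus $\pi|_Y$ is dominant of degree $j$.

By Proposition~\ref{prop:delta}, $x^{\delta-4}\theta$ is a regular $2$-form on $X^\circ$. It is the contraction of the vector field $x^\delta\partial$ with a rational $3$-form whose divisor is $-4\{x=0\}$. This divisor determines the $3$-form up to a scalar, and $\Ga$ has no non-trivial characters, so the $3$-form is invariant. Therefore $x^{\delta-4}\theta$ is invariant and is annihilated by the vector field. It is thus $\pi^*\beta$ for a non-zero rational $2$-form $\beta$ on $Z$. The pullback of $\beta$ to $Y$ is regular, and so is its trace $j\beta$. Hence $p_g(Z)>0$.

Both $x^{d-4}$ and $x^{\delta-4}\partial z$ restrict to sections of $K_Y$. Their ratio is a polynomial of degree $j-1$ over $\C(Z)$. Since $0<j-1<j$, its restriction to $Y$ does not lie in $\C(Z)$. So these sections are not both pulled back from $Z$, and $p_g(Z)<p_g(Y)$.

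If $d\geq4$ then $p_g(Y)>0$, so simplicity of $H^2(Y,\Q)_{\mathrm{prim}}$ implies that the Picard number is one. For $Z$ as above, the image of $H^2(Z,\Q)$ would project to a Hodge substructure of $H^2(Y,\Q)_{\mathrm{prim}}$ with $h^{2,0}=p_g(Z)$. This substructure is neither zero nor everything.
\end{proof}

\section{Limits of Planes}
Let $W\subset X$ be a general member of $|V|$, and let $C\subset Z$ be the corresponding smooth irreducible member of $|H|$. The surface $W$ is integral. By Bertini's theorem it is smooth away from the base locus and the singular points of $X$, but it need not be normal.

Choose a resolution $\tW\to W$, isomorphic over $(C\cap U)\times\A^1$, such that $\pi$ induces a morphism $\tW\to C$. This is a $\PP^1$-fibration. The only horizontal curve outside $(C\cap U)\times\A^1$ is a section $\sigma$, which by Lemma~\ref{lem:endpoint} is contracted to a singular point of $X$. We write $Y$ also for its pullback to $\tW$.

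\begin{lemma}\label{lem:square}
Let $D$ be a $\Q$-divisor on $\tW$. Suppose that $D\cdot E=0$ for every irreducible curve $E$ contracted in $W$, and that for the other irreducible curves the ratio $(D\cdot E)/(Y\cdot E)$ depends only on the image of $E$ in $W$. Then $D^2\geq0$.
\end{lemma}
\begin{proof}
Let $N\subset W$ be a closed subset of dimension at most one outside which the resolution is an isomorphism, and let $\widetilde N$ be its preimage. There is an exact sequence:
\[
H^2(W,\Q)\longrightarrow H^2(\tW,\Q)\oplus H^2(N,\Q)\longrightarrow H^2(\widetilde N,\Q).
\]
Giving a class in $H^2$ of a complete curve is the same as giving its degree on each component. The hypotheses therefore imply that $D$ is the pullback of some $u\in H^2(W,\Q)$.

By Lemma~\ref{lem:ufd} the equation of $W$ lifts to a linear form on the generic fibre. The closure in $\cX$ of the corresponding plane has special fibre supported on $W$. Proper base change gives a ring homomorphism $H^*(W,\Q_\ell)\to H^*(\PP^2,\Q_\ell)$ that sends $Y$ to $d$ times the class of a line. It respects degrees on $H^4$, because both groups are one-dimensional and $Y^2$ has degree $d^2$ on each side. Since $H^2(\PP^2,\Q_\ell)$ is one-dimensional, we obtain $d^2u^2=(u\cdot Y)^2$. These are rational numbers, and so $D^2=u^2\geq0$.
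\end{proof}

Call an irreducible curve on $\tW$ \emph{ordinary} if its image is a curve not contained in the base locus. An ordinary curve is the only curve on $\tW$ with that image. A curve that maps onto a curve in the base locus lies in a fibre of $\tW\to C$.

\begin{lemma}\label{lem:fibre}
Let $\Phi$ be a fibre of $\tW\to C$ with an ordinary component $E_0$. Then:
\begin{enumerate}
\item no other component of $\Phi$ is ordinary;
\item if some other component of $\Phi$ is not contracted in $W$, then there is a curve in the base locus that is the image both of a component of $\Phi$ and of a component of another fibre.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Phi=\sum m_EE$, and let $c_E$ be rational numbers, not all zero, with $\sum m_Ec_E=0$. By Zariski's lemma there is a $\Q$-divisor $D$ supported on $\Phi$ with $D\cdot E=c_E$ for all $E$ and $D^2<0$. After adding a multiple of $\Phi$ we may assume that $D\cdot\sigma=0$.

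If (1) fails, take $c_E$ to be non-zero on just two ordinary components. If (2) fails, take $c_E=Y\cdot E$ for $E\neq E_0$, and let the relation determine $c_{E_0}$. In each case $D$ satisfies the hypotheses of Lemma~\ref{lem:square}, which is a contradiction.
\end{proof}

\section{Limits of Prime Degree}
In this section $d$ is prime. By Lemma~\ref{lem:j} the element $h$ has a prime factor $g\in B$, of degree $e\geq1$. Let $\Delta:=\{g=0\}\subset X$. Fix $x\in V$ not divisible by $g$, and set $\eta:=g/x^e\in\C(Z)$.

The order of vanishing along $\Delta$ restricts to a valuation $\ord$ of $\C(Z)$, with valuation ring $\Lambda$ and uniformiser $\eta$. By Lemma~\ref{lem:linear} its residue field contains a non-constant ratio of elements of $V$. After blowing up we may therefore assume that $\Lambda$ is the local ring of a curve $\Gamma\subset Z$, and that $H\cdot\Gamma>0$. We choose $W$ after making these choices.

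\begin{thm}\label{thm:unibranch}
Let $Y$ be a smooth limit of prime degree $d$ and Picard number one. If the general limit of plane sections has one analytic branch at each of its points, then $Y$ is a surface of degree $d$ in $\PP^3$.
\end{thm}
\begin{proof}
Suppose not. By Lemma~\ref{lem:linear} and Bertini's theorem, $W$ meets $\Delta$ transversally at the generic point of a curve through a general point of $\Delta$. Both divisors are defined by elements of $B$, so by Lemma~\ref{lem:derivation} this curve is the closure of an orbit. Let $E_0\subset\tW$ be its strict transform. The function $\eta$ is pulled back from $C$ and vanishes to order one along $E_0$. Hence $E_0$ is an ordinary component, of multiplicity one, of a fibre $\Phi$.

By Lemma~\ref{lem:endpoint}, the intersection number of $Y$ with the closure of an orbit is the degree of $z/x^d$ on that orbit. Since $\partial^jz$ vanishes on $\Delta$, we have $Y\cdot E_0<j=Y\cdot\Phi$. So another component of $\Phi$ is not contracted. Lemma~\ref{lem:fibre}(2) now gives a curve $\Sigma\subset W$ that is the image of components of two different fibres.

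Choose $p\in\Sigma\cap Y$. The preimage of $p$ in $\tW$ contains no horizontal curve and meets two fibres, so it is disconnected. The normalisation of $W$ therefore has two points over $p$. The pullback of $Y$ to the normalisation passes through both, and maps finitely and birationally onto $Y\cap W$. Thus $Y\cap W$ has two branches at $p$, contrary to the hypothesis.
\end{proof}

To remove the hypothesis on branches we look at the points of $Y$ that escape to infinity as an orbit approaches $\Delta$.

\begin{lemma}\label{lem:coordinate}
Let $T$ be the $\Lambda$-algebra generated by the functions $f/x^k$ with $f\in S_k$, and let $\partial_0:=x^\delta\partial$. Then $T=\Lambda[y]$ for some $y$ with $\partial_0y=1$.
\end{lemma}
\begin{proof}
The curve $C$ meets $\Gamma$ in general points. If the general fibre of $\Delta\dashrightarrow\Gamma$ were reducible then some fibre of $\tW\to C$ would have two ordinary components, contradicting Lemma~\ref{lem:fibre}(1). So $\C(\Gamma)$ is algebraically closed in $\C(\Delta)$. Since $\partial_0$ is non-zero on $\C(\Delta)$, its kernel there is $\C(\Gamma)$.

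Every element of $T[\eta^{-1}]$ is a fraction $f/b$ with $f\in S$ and $b\in B$ coprime and of equal degree. It follows that such an element lies in $T$ if it is regular at the generic point of $\Delta$. Choose $y\in T$ with $\partial_0y=\eta^c$ and $c\geq0$ minimal. If $c>0$ then $y|_\Delta$ lies in $\C(\Gamma)$, and so is the residue of some $a\in\Lambda$. Then $(y-a)/\eta\in T$, which contradicts minimality. Hence $\partial_0y=1$, and $T=\Lambda[y]$ by local nilpotence.
\end{proof}

\begin{thm}\label{thm:71}
Every smooth limit of prime degree $d\leq71$ and Picard number one is a surface of degree $d$ in $\PP^3$.
\end{thm}
\begin{proof}
Suppose that $Y$ is not such a surface. We show that $d\geq\delta(4\delta+2)$, which is at least $72$ by Proposition~\ref{prop:delta}.

Let $z'\in S_d$ be general. Then $Y':=\{z'=0\}$ is a smooth irreducible surface in $X^\circ$ that meets the base locus in finitely many points. Using Lemmas~\ref{lem:j} and~\ref{lem:coordinate}, write:
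\[
z'/x^d=b_0+b_1y+\ldots+b_jy^j,\qquad b_i\in\Lambda.
\]
By generality, each $\ord b_i$ is the least order of the corresponding coefficient of any element of $S_d$. In particular $b_0$ is a unit. The number $o:=\ord b_j$ is the multiplicity of $g$ in $h$, so $1\leq o\leq d-j\delta$. Let $m<j$ be the largest index such that $b_m$ is a unit.

Consider the roots of this polynomial over the completion of $\C(Z)$ at $\ord$. Exactly $j-m$ of them have negative order, and these orders sum to $-o$. Let $\xi$ be one whose order $-\omega$ is closest to zero. The Newton polygon shows that:
\begin{equation}\label{eq:newton}
\ord b_i-i\omega\geq-m\omega\qquad\text{for all }i.
\end{equation}
Sending $y$ to $\xi$ defines a valuation of $\C(Y')$. Normalise it to a valuation $\nu$ with value group $\Z$, so that $\nu=r\ord$ on $\C(Z)$. The ramification index $r$ is at most the number of conjugates of $\xi$ over the completion, and these all have order $-\omega$. Hence $r\omega\leq o$.

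Evaluate $\nu$ on sections of powers of $L$ by trivialising $L$ near the centre of $\nu$, and set $\varphi:=\nu(x)$. If $\varphi=0$ then $\nu$ is non-negative on $T$, whereas $\nu(y)<0$. So $\varphi>0$. Since $V/x\subset\Lambda$, the centre of $\nu$ lies in the base locus. It is therefore a point $p\in Y'$. Choose $f\in S_d$ with $f(p)\neq0$. The coefficients of $f/x^d$ also satisfy~\eqref{eq:newton}, so $-d\varphi=\nu(f/x^d)\geq-rm\omega$. Therefore:
\begin{equation}\label{eq:upper}
d\varphi\leq mo\leq m\big(d-(m+1)\delta\big).
\end{equation}

We next bound $\varphi$ from below. Let $\mathfrak a_n\subset\cO_{Y',p}$ be the ideal of functions of value at least $n$. It contains $\mathfrak m_p^n$, so by the Hilbert--Burch theorem it has at most $n+1$ minimal generators. As $\mathfrak m_p\mathfrak a_n\subset\mathfrak a_{n+1}$, we have $\dim\mathfrak a_n/\mathfrak a_{n+1}\leq n+1$. If $f\in B_k$ is not divisible by $g$ then $f/x^k$ is a unit of $\Lambda$, and so $\nu(f)=k\varphi$. Any complement of $gB_{k-e}$ in $B_k$ thus injects into $\mathfrak a_{k\varphi}/\mathfrak a_{k\varphi+1}$. This gives the first of the inequalities
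\[
\dim B_k-\dim B_{k-e}\leq k\varphi+1,\qquad \dim S_k-\dim S_{k-\delta}\leq\dim B_k,
\]
and the second holds because $B=\ker\partial$. Summing them yields:
\[
\dim S_k\leq\frac{\varphi}{e\delta}\cdot\frac{k^3}{6}+O(k^2).
\]
Comparing with Proposition~\ref{prop:X}(1), we find that $\varphi\geq e\delta\geq\delta$.

Substituting this into~\eqref{eq:upper} shows that $m\geq1$ and $d(m-\delta)\geq\delta m(m+1)$. In particular $m>\delta$. Since $m$ and $\delta$ are integers,
\[
m(m+1)-(4\delta+2)(m-\delta)=(m-2\delta)(m-2\delta-1)\geq0.
\]
It follows that $d\geq\delta(4\delta+2)$.
\end{proof}

\begin{remark}
We do not know whether the bound $d\leq71$ can be removed. A counterexample would dominate a surface of smaller but positive geometric genus, and its general limit of plane sections would have several branches at a base point.
\end{remark}

\appendix
\section{Construction of the Degeneration}\label{app}
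One can always degenerate $\PP^3$ to a cone over $Y$, in the manner of Pinkham~\cite{Pin}. We obtain Proposition~\ref{prop:X} by choosing a model as far from that cone as possible; the idea of improving a model in this way goes back to Langton~\cite{Lan}.

Let $\KK$ be the field of Puiseux series, with valuation $\val$, valuation ring $\OO$, and maximal ideal $\mathfrak m$. Let $Q$ be the $d$th Veronese subring of $\KK[x_0,\ldots,x_3]$, graded so that $F$ has degree one, and set:
\[
A:=\bigoplus_{k\geq0}H^0(\cY,\cL^{kd})\otimes\OO.
\]
Then $A\otimes\KK=Q/(F)$. By Kodaira vanishing $A/\mathfrak mA=\bigoplus_kH^0(Y,kdL)$, which is a finitely generated normal domain. Fix a homogeneous presentation $A=\OO[X_1,\ldots,X_s]/(f_1,\ldots,f_q)$.

\begin{definition}
A \emph{lifting} consists of homogeneous elements $u_1,\ldots,u_s\in Q$ that map to the $X_i$, together with homogeneous polynomials $f_{i,l}\in\KK[X_1,\ldots,X_s]$ of degree $\deg f_i-l$, such that:
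\[
f_i(u)+\sum_{l\geq1}F^lf_{i,l}(u)=0\qquad\text{for all }i.
\]
Its \emph{size} is the maximum of $-\val(c)/l$ over all $i$, all $l$, and all coefficients $c$ of $f_{i,l}$.
\end{definition}

Liftings exist, because $F$ and any choice of the $u_i$ generate $Q$. They are the points of a closed subvariety of an affine space over $\KK$.

\begin{lemma}\label{lem:model}
Given a lifting of size at most $\mu\in\Q$, set $z:=t^{-\mu}F$ and $\cR:=\OO[u,z]\subset Q$. Then $\Proj\cR$ has all the properties in Proposition~\ref{prop:X} except possibly \textup{(2)}, and $R=\cR/\mathfrak m\cR$.
\end{lemma}
\begin{proof}
The bound on the size gives $f_i(u)\in z\cR$. Hence $A$ surjects onto $\cR/z\cR$. The composition with the map to $Q/(F)$ is injective, so $\cR/z\cR=A$. The graded pieces of $\cR$ and $A$ are free over $\OO$. It follows that $z$ is a non-zero-divisor in $\cR/\mathfrak m\cR$, with quotient the normal domain $A/\mathfrak mA$. Thus $\cR/\mathfrak m\cR$ is a normal domain with the same Hilbert function as $Q$.

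By Reider's theorem~\cite{Rei}, $dL=K_Y+4L$ has no base points. So the elements of $\cR_1$ have no common zero, and $z$ cuts out $\cY$ as an ample Cartier divisor. Normality identifies $\cR/\mathfrak m\cR$ with the section ring $R$. Only finitely many series are involved, so everything is defined over $\C[[t]]$ after we replace $t$ by a root.
\end{proof}

\begin{lemma}\label{lem:min}
There is a lifting of least size, and this size is a rational number.
\end{lemma}
\begin{proof}
The normal sequence of the generic fibre of $\cY$ in $\PP^3$, with the normal bundle identified with $\cO(d)$ by means of $F$, gives a class $\kappa\in H^1(\cY,T_{\cY}\otimes\cL^{-d})\otimes\KK$. Here $T_{\cY}$ is the relative tangent bundle. The Euler sequence shows that $T_{\PP^3}(-d)$ has no non-zero section on the generic fibre, so $\kappa\neq0$. In the situation of Lemma~\ref{lem:model}, the normal sequence of $\cY$ in $\Proj\cR$ shows that $t^\mu\kappa$ lies in the image of the finitely generated module $H^1(\cY,T_{\cY}\otimes\cL^{-d})\otimes\OO$. Hence the sizes of liftings are bounded below.

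For a subvariety of a torus over $\KK$, the coordinatewise valuations of its points are precisely the rational points of a finite union of closed rational polyhedra~\cite[\S\S3.2--3.3]{MS}. Apply this to each stratum of the variety of liftings, stratified by which coordinates vanish. The size is a maximum of finitely many rational linear functions on these polyhedra. Being bounded below, it attains its minimum at a rational point.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:X}]
Apply Lemma~\ref{lem:model} to a lifting of least size $\mu$. Suppose that $R\to R/(z)$ has a graded section. Lift the images of the $X_i$ under this section to elements $u_i'\in u_i+z\cR$. Then $\cR=\OO[u',z]$, and:
\[
f_i(u')\in z\cR\cap\mathfrak m\cR=z\mathfrak m\cR.
\]
We can therefore write $f_i(u')+\sum_{l\geq1}z^lf'_{i,l}(u')=0$, where all coefficients of the $f'_{i,l}$ have positive valuation. The elements $u_i'$ and the polynomials $t^{-l\mu}f'_{i,l}$ form a lifting of size less than $\mu$. This contradiction proves (2).
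\end{proof}

\end{document}
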